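# Infinitely many overtwisted discs and loose Legendrian knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dymara proved that two Legendrian knots in an overtwisted 3-sphere with the same classical invariants are isotopic if they miss a common overtwisted disc. We show that without a common disc there can be infinitely many isotopy classes of loose knots. Every closed 3-manifold with a weakly fillable contact structure carries an overtwisted one with infinitely many non-isotopic overtwisted discs and a formally trivial contactomorphism of infinite order. For the sphere studied by Dymara, the contact mapping class group is infinite dihedral. This corrects the value $\mathbb Z/2\oplus\mathbb Z/2$ in the literature. For infinitely many other overtwisted spheres, the parametric h-principle fails in higher homotopy groups.

## 1. Introduction

Contact structures are positive and cooriented, contactomorphisms preserve coorientations, and knots are oriented. Write $\mathcal C(M)\subset\mathcal D(M)$ for the spaces of contact structures and plane fields on $M$. A contactomorphism is *formally trivial* if Gray's theorem produces it from a loop in $\mathcal C(M)$ that is contractible in $\mathcal D(M)$.

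Let $\xi_k$ be the overtwisted structure on $S^3$ with $d_3=k-\frac12$, where the tight structure has $d_3=-\frac12$. The structure $\xi_1$ is called $\zeta_1$ in [D2] and $\xi_{-1}$ in [V].

### Previous results

Eliashberg's h-principle [E1] and Dymara's classification of loose knots [D1, D2] both require a fixed overtwisted disc. The best results without this hypothesis are as follows.

* Vogel [V] found two non-isotopic overtwisted discs in $(S^3,\xi_1)$, and pairs of non-isotopic loose unknots with equal invariants. His paper also states a result attributed to Chekanov: $\pi_0\mathrm{Cont}(S^3,\xi_k)$ is $\mathbb Z/2\oplus\mathbb Z/2$ for $k=1$ and $\mathbb Z/2$ otherwise.
* Fernández [F] proved the full h-principle when the Euler class violates Eliashberg's bound. This never applies to a rational homology sphere.

Formally trivial contactomorphisms of infinite order were known on certain *tight* connected sums [FM].

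### New results

**Theorem A.** *Let $(Y,\xi)$ be a closed connected weakly fillable contact 3-manifold, for example the tight sphere. Let $M=(Y,\xi)\#(S^3,\xi_1)$.*

1. *$M$ has a formally trivial contactomorphism $\varphi$, supported in a ball, such that for every overtwisted disc $e$ the discs $\varphi^j(e)$, $j\in\mathbb Z$, are pairwise not contact isotopic.*
2. *If $t+r$ is odd and $t+|r|>-1$, then $M$ contains infinitely many loose unknots with $(tb,rot)=(t,r)$ that are formally isotopic but pairwise not Legendrian isotopic.*

**Theorem B.** *$\pi_0\mathrm{Cont}(S^3,\xi_1)\cong\mathbb Z/2*\mathbb Z/2$. This group acts transitively on the set $\mathcal O$ of isotopy classes of overtwisted discs, and one free factor is the stabiliser of a class. For $k\ne1$, all overtwisted discs in $(S^3,\xi_k)$ are isotopic.*

**Theorem C.** *In $(S^3,\xi_1)$, consider Legendrian knots of a given knot type of genus $\mathsf g$, with $(tb,rot)=(t,r)$ and $t+r$ odd.*

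1. *If $t+|r|>2\mathsf g-1$, the isotopy classes of loose knots correspond bijectively to the infinite set $\mathcal O$. The complete invariant is the class of any overtwisted disc in the complement.*
2. *If these invariants occur in the tight sphere, there is exactly one loose isotopy class.*

*Moreover, $\mathbb Z/2*\mathbb Z/2$ acts freely and transitively on the isotopy classes of non-loose unknots with $(tb,rot)=(n,\pm(n-1))$, for each $n\geq1$ and each sign.*

These are the only invariants of non-loose unknots [EF], so this classifies all Legendrian unknots in $\xi_1$ up to isotopy. It also classifies all loose knots in any knot type whose maximal $tb$ in the tight sphere is $2\mathsf g-1$, such as positive torus knots. For other knot types, the range between (1) and (2) remains open.

**Theorem D.** *Let $k=ab$, where $a,b\ge1$ and $a+b+2$ is prime. On the components of $\xi_k$, the inclusion $\mathcal C(S^3)\to\mathcal D(S^3)$ is an isomorphism on $\pi_1$ but is not a weak homotopy equivalence.*

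### The disagreement with [V]

Theorems A–C confirm the non-isotopic discs and loose unknots found in [V], but contradict its upper bounds for $\xi_1$. One can see without gauge theory that those bounds need correction. According to [V], a group of order four acts on a set of exactly two isotopy classes of oriented non-loose unknots with $tb=1$. But this action is free, by the elementary Lemma 6.2. Our proofs use no result of [V].

### Method

We construct a loop of contact structures from two $\mathbb Z/4$-invariant models of $\xi_1$. One has a Stein fillable quotient and the other an overtwisted quotient. A count of monopoles along the loop, in the style of Ruberman [Ru], turns out to be an odd integer. Overtwisted covers of fillable lens spaces go back to Gompf [Go], and equivariant Seiberg–Witten contact invariants appear in [Ro, IT].

The upper bound in Theorem B follows the idea of Giroux [Gi] and Vogel of sweeping $S^3$ out by spheres. The use of surfaces that violate the Bennequin bound comes from [F].

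## 2. Isotopy classes of overtwisted discs

Let $\Delta=\{z=0,\ \rho\le\pi\}$ in $(\mathbb R^3,\ker(\cos\rho\,dz+\rho\sin\rho\,d\theta))$. An *overtwisted disc* is the germ along $\Delta$ of a contact embedding. Every disc has disjoint parallel copies. For $(M,\xi)$ closed, connected and overtwisted, let $\mathcal O(M,\xi)$ be the set of contact isotopy classes of discs, and put
$$N(M,\xi)=\ker\big(\pi_1(\mathcal C(M),\xi)\to\pi_1(\mathcal D(M),\xi)\big).$$

Let $A\subset M$ be a finite union of disjoint balls and discs, possibly empty, and keep all structures fixed near $A$. Eliashberg's theorem [E1] says that $\mathcal C\to\mathcal D$ is a weak equivalence if an overtwisted disc is fixed as well.

We use the following reformulation. Let $\mathcal E$ be the space of pairs consisting of a contact structure and an overtwisted disc in $M\setminus A$. Let $\mathcal F$ be the space of pairs consisting of a plane field and an *adapted frame*: a positive frame at a point of $M\setminus A$ that begins with a positive basis of the plane. The derivative at the centre of the disc gives a weak equivalence
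$$\mathcal E\to\mathcal F. \tag{1}$$
Indeed, up to homotopy both spaces fibre over the frame bundle of $M\setminus A$, and Eliashberg's theorem applies to the fibres.

**Lemma 2.1.** *(a) Disjoint overtwisted discs are isotopic. (b) Through Gray's theorem, $N(M,\xi)$ acts freely and transitively on $\mathcal O(M,\xi)$.*

*Proof.* Suppose that discs $e_0,e_1$ miss a third disc $e'$, and let $v$ be a path of $\xi$-adapted frames between them. Push $v$ off $e'$. By (1) with $A=e'$, the path $(\xi,v)$ lifts up to homotopy to a path in $\mathcal E$ from $(\xi,e_0)$ to $(\xi,e_1)$. Its projection to $\mathcal C$ is a loop that contracts through plane fields fixed near $e'$. By Eliashberg's theorem, it contracts in $\mathcal C$. Since $\mathcal E\to\mathcal C$ is a fibration by Gray's theorem, $e_0$ and $e_1$ are isotopic. This proves (a).

Now take $A=\emptyset$. The fibres of $\mathcal F\to\mathcal D$ are connected. By (1), the group $\pi_1\mathcal C$ therefore acts transitively on $\mathcal O$. The stabiliser of a class is the image $I$ of $\pi_1\mathcal E$, and $I$ surjects onto $\pi_1\mathcal D$. The first paragraph, with $e_0=e_1$, shows that $I\to\pi_1\mathcal D$ is injective. So $I$ is a complement to $N$, which proves (b). ∎

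We will also use that a Darboux ball can be shrunk into any neighbourhood of an interior point by a contact isotopy supported near the ball. Hence finitely many discs or knots can be moved off it simultaneously.

## 3. Monopoles and cyclic covers

### 3.1 The Kronheimer–Mrowka invariant

Let $X$ be a compact connected oriented 4-manifold with contact boundary $(\partial X,\eta)$. Let $\mathfrak s$ be a relative spin$^c$ structure, that is, one identified on $\partial X$ with the structure of $\eta$. Kronheimer and Mrowka [KM] attach a symplectic cone to $X$ and consider monopoles asymptotic to the canonical solution on the cone.

We call the auxiliary choices (contact form, metric, extension of the canonical configuration, perturbation) a *datum*. The data over a fixed $\eta$ form a contractible space. We use three facts.

**(K1)** The moduli space is the compact zero set of a Fredholm section over a connected Hilbert manifold $\mathcal B$. There are no reducibles, the determinant line is orientable over $\mathcal B$, and generic perturbations give transversality [KM]. Compactness and transversality also hold over compact families of data in which $\eta$ varies [Mu, IKMT].

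The index is the relative Euler number of $S^+$. If $\partial X$ is a rational homology sphere, it equals
$$\operatorname{ind}(X,\eta)=\tfrac14\big(c_1(\mathfrak s)^2-2\chi(X)-3\sigma(X)\big)-d_3(\eta). \tag{2}$$
In index zero, the signed count of solutions is an invariant $m(X,\eta)\in\mathbb Z/\pm1$.

**(K2)** A weak symplectic filling, with its canonical $\mathfrak s$, has index zero and $m=\pm1$ [KM].

**(K3)** If $\eta$ is overtwisted, then $m=0$ [MR].

For the quotient of $X$ by a cyclic group acting freely away from one interior point, define the index and $m$ using invariant configurations on $X$.

### 3.2 Resolving a cone point

Let $\mathbb Z/n$ act on $B^4\subset\mathbb C^2$ by scalars. Put $C_n=B^4/(\mathbb Z/n)$ and $L_n=\partial C_n=L(n,1)$. This lens space also bounds the disc bundle $W_n$ over $S^2$ with Euler number $-n$.

Every spin$^c$ structure on $L_n$ extends over the orbifold $C_n$. It also extends over $W_n$ so that $r=\langle c_1,[S^2]\rangle$ satisfies $|r|\le n$.

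**Lemma 3.1.** *Let $Z$ be a connected spin$^c$ cobordism from $L_n$ to a nonempty contact boundary. With the extensions above, $C_n\cup Z$ and $W_n\cup Z$ have the same index. If it is zero, they have the same invariant $m$.*

*Proof.* Give $L_n$ the round metric and attach cylindrical ends. Both $C_n$ and $W_n$ have $b_1=b^+=0$, so each carries exactly one reducible solution.

Give $C_n$ a metric of positive scalar curvature. Then the reducible is flat, it is the only finite-energy solution, and its Dirac operator is invertible.

The union $C_n\cup-W_n$ is the weighted projective plane $\mathbb P(1,1,n)$. Its spin$^c$ structure is the canonical one twisted by $\mathcal O(j)$, where $2j+n+2=\pm r$. Thus $-n-1\le j\le-1$. In this range all cohomology of $\mathcal O(j)$ vanishes, because $\mathcal O(j)$ and its Serre dual $\mathcal O(-n-2-j)$ both have negative degree. So the Dirac index on $W_n$ is zero. After a generic compactly supported perturbation, this Dirac operator is invertible too. There are then no irreducible solutions on $W_n$, since their expected dimension is $-1$.

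Equality of the indices follows by excision. Now stretch the neck along $L_n$. Each cap has a single solution, which is an unobstructed reducible. The gluing theorem along a lens space [FS, Ni] then identifies both zero-dimensional moduli spaces, up to overall orientation, with the moduli space on $Z$ with a cylindrical end. For neck stretching in the presence of a conical end, see [KMOS, §6]. ∎

### 3.3 Two invariant contact structures

Fix $a,b\ge1$, and put $n=a+b+2$ and $G=\mathbb Z/n$. Perform Legendrian surgery on the unknot with $a$ positive and $b$ negative stabilisations. This gives a contact structure $\eta_1$ on $L_n$, Stein filled by $W_n$ with $r=a-b$.

Choose a Darboux ball $B\subset L_n$, and let $\eta_0$ be the result of a full Lutz twist away from $B$. Then $\eta_0$ is overtwisted, and it is homotopic to $\eta_1$ rel $B$ as a plane field. Lifting to $S^3$ gives $G$-invariant contact structures $\zeta_0,\zeta_1$, joined by a path $h$ of $G$-invariant plane fields.

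**Lemma 3.2.** *Each $\zeta_i$ is isotopic to $\xi_{ab}$. If $n=4$, the lift of $\eta_i$ to $L_2$ has $d_3=\frac14$.*

*Proof.* Consider a $q$-fold cover of $L_n$. The difference $d_3(\tilde\eta)-q\,d_3(\eta)$ does not depend on $\eta$. To see this, apply (2) to a spin$^c$ manifold bounding several copies of $L_n$, over which the cover extends. Such a manifold exists because $\Omega_3^{\mathrm{spin}^c}(B\mathbb Z/q)$ is finite. The relative Euler number, $c_1^2$ and $\chi$ are multiplicative, and the signature defect depends only on the boundary cover.

By (2), $d_3(\eta_i)=-\frac14\big(1+(a-b)^2/n\big)$. The quotient of the tight sphere bounds the holomorphic disc bundle, so it has $d_3=-\frac14\big(1+(n-2)^2/n\big)$. The difference is $ab/n$.

On $S^3$ we therefore get $d_3(\zeta_i)=-\frac12+ab$. This is not the tight value, so $\zeta_i$ is overtwisted and isotopic to $\xi_{ab}$ [E1, E2]. For $n=4$, on $L_2$ we get $-\frac14+\frac12$. ∎

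Let $V$ be a connected weak filling of $(Y,\xi)$. Attach a copy of $V$ to $B^4$ by boundary connected sum at each lift of $B$:
$$X=B^4\,\natural\,nV.$$
The group $G$ acts on $X$, freely away from the origin. We keep the names $\zeta_i$ and $h$ for the extensions to $\partial X=S^3\#nY$ by copies of $\xi$.

The manifold $W_n\natural V$ weakly fills $\eta_1\#\xi$. Restrict its canonical spin$^c$ structure to the complement of a smaller copy of $W_n$, lift it, and extend it over the ball. This gives an equivariant relative spin$^c$ structure for $(X,\zeta_1)$. Transport along $h$ gives one for $(X,\zeta_0)$. Choose $G$-invariant data, so that $G$ acts on the two configuration spaces $\mathcal B_0,\mathcal B_1$.

**Lemma 3.3.** *For $H\subset G$, the fixed set $\mathcal B_i^H$ is the connected configuration space of $X/H$. For $H=G$ the index is zero, and the invariants are $m_0=0$ and $m_1=\pm1$.*

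*Proof.* The gauge group $\mathcal G$ acts freely. So a fixed gauge class has an invariant representative, unique up to invariant gauge transformations, provided $H^1(H;\mathcal G)=0$. The identity component of $\mathcal G$ is a real vector space. Its component group is $H^1(X,\partial X;\mathbb Z)=H^1(V,\partial V;\mathbb Z)^{\oplus n}$, whose summands $H$ permutes freely. Both have vanishing $H^1(H;-)$, which proves the first claim.

Since $X/G=C_n\natural V$, the second claim follows from Lemma 3.1, (K2) and (K3). ∎

We use the usual finite-dimensional reduction of the Seiberg–Witten section $s$. Choose a finite-dimensional $G$-invariant space $E$ of sections that spans the cokernels along the compact set $s^{-1}(0)$. Near that set,
$$U=\{(x,v)\in\mathcal B_i\times E: s(x)=v(x)\}$$
is a finite-dimensional $G$-manifold. The projection
$$f:U\to E \tag{3}$$
is equivariant and has the same zeros as $s$. It computes the counts of $s$ on fixed sets and in associated bundles. At a fixed point $x$, the virtual representation $T_xU-E$ is the equivariant index.

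## 4. A loop of infinite order

We prove Theorem A(1). Take $a=b=1$, so that $G=\mathbb Z/4=\langle g\rangle$ and $\zeta_0\cong\zeta_1\cong\xi_1$ on $S^3$. Let $A\subset S^3$ be the union of the four lifts of $B$.

**Step 1: the loop.** Both $\zeta_i$ have overtwisted discs outside $A$. Lift $h$ to a path in $\mathcal F$ between the frames of these discs. By (1), $h$ is homotopic, rel endpoints and rel $A$, to a path $\gamma$ of contact structures. Set
$$\lambda=\gamma\cdot(g\gamma)^{-1}.$$
Since $gh=h$, this loop contracts through plane fields rel $A$. Gray's theorem turns it into a formally trivial contactomorphism $\varphi$ of $(S^3,\zeta_0)$, supported outside $A$.

Extend $\lambda$ by a constant to $\partial X=S^3\#4Y$. We claim that it has infinite order in $\pi_1\mathcal C(\partial X)$. Transport of relative spin$^c$ structures depends only on the homotopy class of a path of plane fields. So the structures of §3.3 correspond along both $\gamma$ and $g\gamma$.

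**Step 2: the equivariant index.** For both $i=0$ and $i=1$ we have
$$\operatorname{ind}(X)=-1,\qquad\operatorname{ind}(X/\langle g^2\rangle)=-1,\qquad\operatorname{ind}(X/G)=0. \tag{4}$$
The copies of $V$ contribute nothing to the relative Euler number. The first equality is then (2) for $B^4$ with $d_3=\frac12$. The third is Lemma 3.3.

For the second, replace $C_2$ by $W_2$ using Lemma 3.1. By (2) and Lemma 3.2, the index is $\frac14(-r^2/2-1)-\frac14$ with $r\in\{0,\pm2\}$. It is an integer, so $r=\pm2$ and the index is $-1$.

Let $\mathrm{sgn}$ be the real line on which $g$ acts by $-1$. The irreducible real representations of $G$ are the trivial line, $\mathrm{sgn}$, and the rotation plane. Thus (4) says that the equivariant index at every fixed configuration is $-\mathrm{sgn}$. In particular, $g$ reverses the orientation of the determinant line on both $\mathcal B_0$ and $\mathcal B_1$.

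**Step 3: an integer count.** Transport of orientations along $g\gamma$ is the conjugate by $g$ of transport along $\gamma$. The two signs from Step 2 cancel, so orientations return to themselves around $\lambda$.

Since the index is $-1$, a generic loop of data over $\lambda$ has a finite moduli space. Its signed count is an integer $\nu$, and the count for $\lambda^j$ is $j\nu$. A null-homotopy of $\lambda^j$ would exhibit these points as the boundary of a compact oriented 1-manifold, forcing $j\nu=0$. It therefore suffices to show that $\nu$ is odd.

**Step 4: parity.** Choose generic data $\delta_i$ over $\zeta_i$. Their moduli spaces are empty. Choose generic paths of data $\alpha_i$ over $\zeta_i$ from $\delta_i$ to $g\delta_i$, and $\tilde\gamma$ over $\gamma$ from $\delta_0$ to $\delta_1$. The loop
$$\tilde\gamma\cdot\alpha_1\cdot(g\tilde\gamma)^{-1}\cdot\alpha_0^{-1}$$
lies over $\lambda$. The paths $\tilde\gamma$ and $g\tilde\gamma$ carry the same number of solutions. Hence $\nu\equiv\#\alpha_0+\#\alpha_1\pmod2$, where $\#$ counts solutions along a path.

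Modulo 2, $\#\alpha_i$ is the count for the family over the circle given by the mapping torus of $g$. This count does not depend on the data. We can therefore compute it from the invariant datum, as the mod 2 Euler number of the mapping torus of (3).

Perturb $f$ equivariantly, slightly and near its zero set, in three stages.

1. Make $f^G:U^G\to E^G$ transverse to zero. It then has $m_i$ zeros modulo 2. At each zero $x$ we have $E\cong T_xU\oplus\mathrm{sgn}$, so adding a small equivariant linear term makes $df_x$ injective. These zeros are now isolated in $U$, with cokernel $\mathrm{sgn}$.
2. On $U^{g^2}\setminus U^G$ the group $G/\langle g^2\rangle$ acts freely, and $\dim U^{g^2}-\dim E^{g^2}=-1$. Transversality on the quotient removes all zeros there.
3. On $U\setminus U^{g^2}$ the group $G$ acts freely, and $\dim U-\dim E=-1$. Remove those zeros too.

In the mapping torus, each remaining zero gives a circle whose obstruction bundle is the Möbius band. It contributes $1$ modulo 2. Thus $\#\alpha_i\equiv m_i$, and
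$$\nu\equiv m_0+m_1\equiv1\pmod2.$$
So $\lambda$ has infinite order in $N(\partial X,\zeta_0)$.

**Step 5: descent to $M$.** Form $M$ by attaching $Y$ at just one of the four balls, and extend $\varphi$ by the identity. Let $e$ be an overtwisted disc in $S^3\setminus A$, and suppose that $\varphi^j(e)$ is isotopic to $e$ in $M$.

Using parallel copies along the isotopy, join these two discs by a finite chain in which consecutive discs are disjoint. Move the chain off the other three balls, keeping its ends fixed. The chain now lies in $\partial X$. By Lemma 2.1(a), $\varphi^j(e)$ and $e$ are isotopic in $\partial X$. By Lemma 2.1(b), $\lambda^j$ is trivial there, so $j=0$.

Thus $\lambda$ has infinite order in $N(M)$. Lemma 2.1(b) now gives the conclusion for every disc. ∎

## 5. The mapping class group of the sphere

We use the following facts from convex surface theory [Gi, H1, H2]; see also [HT, §2].

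* A convex sphere with disconnected dividing set has overtwisted discs arbitrarily close to it on both sides.
* A product bounded by two convex surfaces, closed or with standard Legendrian boundary, is a finite stack of bypass attachments and invariant layers.
* Bypasses along disjoint arcs commute. The result is determined up to contactomorphism by the dividing set and the arcs.
* On a sphere with connected dividing set there are two types of attaching arc, distinguished by the cyclic order of their three points on the dividing curve. One is trivial and gives an invariant layer. The other gives three dividing curves.

We also use that a tight contact structure on a ball is determined by its boundary [E2].

Let $\xi$ be overtwisted on $S^3$. Call a sphere $S$ *splitting* if both complementary balls are overtwisted. By Lemma 2.1(a), all overtwisted discs that miss $S$ lie in one class $[S]\in\mathcal O$. Being splitting, and the class $[S]$, are unchanged by $C^0$-small ambient isotopies. Every class arises this way, from the boundary of a thin neighbourhood of a disc.

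A *sweepout* is a finite nested sequence of balls with convex boundaries, called its *levels*, with the following properties. The first ball and the complement of the last are tight. Each step adds one bypass or an invariant layer.

Some level has disconnected dividing set, since otherwise all steps are trivial and $\xi$ is tight. That level is splitting. Any two splitting levels have the same class, because a disc in the smaller ball misses both. So every sweepout has a well-defined class in $\mathcal O$.

### Flips

Take a tight ball with convex boundary and two disjoint bypasses attached to it from outside, along arcs $\alpha$ and $\beta$. Suppose that attaching either one alone gives a sphere, $S_\alpha$ or $S_\beta$, with disconnected dividing set. Suppose that attaching both leaves a tight complementary ball. We call the ordered pair $([S_\alpha],[S_\beta])$ a *flip*.

**Lemma 5.1.** *Any two flips, in any two contact 3-spheres, are related by a contactomorphism.*

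*Proof.* The boundary of the first ball has a single dividing curve $\Gamma$, which bounds discs $R_\pm$. Write $\alpha$ as a chord $p_1p_2$ in $R_+$ followed by a chord $p_2p_3$ in $R_-$. Describe $\beta$ in the same way by points $q_1,q_2,q_3$. Since $\alpha$ is nontrivial, the cyclic order of the $p_i$ is determined.

After attaching $\alpha$, the three arcs of $\Gamma\setminus\alpha$ lie on three different circles. Attaching $\beta$ makes the dividing set connected, so each of these arcs contains exactly one $q_i$. The chords $p_1p_2$ and $q_1q_2$ are disjoint, so the point between $p_1$ and $p_2$ is $q_3$. Likewise, the point between $p_2$ and $p_3$ is $q_1$. The cyclic order is therefore
$$p_1,\ q_3,\ p_2,\ q_1,\ p_3,\ q_2.$$
This determines $(\Gamma,\alpha,\beta)$ up to isotopy. Uniqueness of bypass attachments and of the two tight balls proves the lemma. ∎

Choose a polar chart $S^2\times\mathbb R\to S^3$, that is, the standard one followed by a diffeomorphism of $S^3$. A *graph* is a sphere in the chart transverse to the $\mathbb R$ direction.

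**Lemma 5.2.** *The classes of two splitting graphs in the same chart are joined by finitely many flips.*

*Proof.* Make the graphs $S,S'$ transverse. If they are disjoint, their classes agree. Otherwise, the intersection circles $c$ divide $S^2$ into two subsurfaces $P$ and $Q$, according to which graph is higher. The region between the graphs consists of a product over $P$ and a product over $Q$, meeting along $c$.

Apply a $C^0$-small ambient isotopy to the whole configuration so that $c$ becomes Legendrian with negative twisting. Near each component of $c$, we may arrange the standard model
$$\ker\big(\sin(2\pi lz)\,dx+\cos(2\pi lz)\,dy\big),\qquad z\in\mathbb R/\mathbb Z,\quad l>0,$$
with the two spheres given by $y=\mp x$. Make the remaining parts of the spheres convex by a small perturbation. The classes do not change.

Decompose the two products into bypasses and invariant layers. This gives increasing sequences of convex surfaces $P_0,\dots,P_u$ and $Q_0,\dots,Q_w$ with boundary $c$. Near $c$ they are half-planes in the model. Round the corners monotonically to obtain a grid of convex spheres $S_{ij}=P_i\cup Q_j$. Two opposite corners of the grid are $S_{0w}=S$ and $S_{u0}=S'$.

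Fix a bypass sequence from a Darboux ball up to $S_{00}$, and one from $S_{uw}$ up to the complement of a Darboux ball. Every monotone path across the grid now gives a sweepout. The two boundary paths have classes $[S]$ and $[S']$. They are related by moves across single squares, and each move changes just one level.

Suppose that a move changes the class. Then no level common to the two sweepouts is splitting, so all common levels have connected dividing set. Hence the ball below the square and the ball above it are tight. Each sweepout has a level with disconnected dividing set, and this must be the level that changes. The move is therefore a flip. ∎

**Lemma 5.3.** *Every polar chart contains a splitting graph.*

*Proof.* Levels near the poles bound tight balls. Over the remaining compact range, perturb the family of characteristic foliations to be generic in the sense of Sotomayor [So]. By Gray's theorem this amounts to a $C^\infty$-small change of the levels, which remain graphs.

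Morse–Smale levels, which are convex, are now dense. Every other level has just one degeneracy, unfolded transversally. It is a saddle-node, a double closed leaf, or a saddle connection.

Suppose that no level is splitting. Then every convex level has connected dividing set. No level has a closed leaf: otherwise closed leaves would occur on an interval of levels, and a convex level in that interval would have disconnected dividing set.

By [Gi, §2], the only nonconvex levels are then those with a connection from a negative saddle to a positive saddle. These levels are isolated, and crossing one attaches a bypass [H2]. Each such bypass is trivial, because the dividing sets on both sides are connected. Thus $\xi$ is tight, a contradiction. ∎

**Proof of Theorem B.** Any two splitting spheres are levels of two polar charts that are joined by a path of charts. By Lemma 5.3, each chart on the path has a splitting graph, and this remains a graph in nearby charts. Compactness and Lemma 5.2 show that any two elements of $\mathcal O$ are joined by flips.

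By Theorem A(1), $\mathcal O(S^3,\xi_1)$ is infinite, so $\xi_1$ contains flips. By Lemma 5.1, no other $\xi_k$ does. Hence $\mathcal O(S^3,\xi_k)$ is a single point for $k\ne1$.

Put $\mathcal M=\pi_0\mathrm{Cont}(S^3,\xi_1)$. It acts transitively on $\mathcal O$ by Lemma 2.1, so it is infinite. An element that fixes the class $o$ of a disc $e$ has a representative that fixes $e$. By Cerf's theorem [Ce] and Gray's theorem, the stabiliser of $o$ is therefore a quotient of
$$\pi_1\mathcal C(S^3\text{ rel }e)\cong\pi_1\mathcal D(S^3\text{ rel }e)\cong\pi_4(S^2)=\mathbb Z/2,$$
as in [D1]. Let $\tau$ generate it.

Choose a flip $(o,o')$. Its reverse is also a flip, so by Lemma 5.1 some $\sigma\in\mathcal M$ exchanges $o$ and $o'$. The graph of flips is connected, and $\mathcal M$ is transitive on its oriented edges. Hence $\sigma$ and $\tau$ generate $\mathcal M$.

We have $\sigma^2\in\{1,\tau\}$. If $\sigma^2=\tau$, then $\mathcal M$ would be finite. So $\sigma^2=\tau^2=1$, and $\mathcal M$ is an infinite quotient of $\mathbb Z/2*\mathbb Z/2$. Every proper quotient of this group is finite, so $\mathcal M=\langle\sigma\rangle*\langle\tau\rangle$. ∎

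## 6. Legendrian knots

Let $T$ be a transverse knot with a Seifert surface $\Sigma$ such that $sl(T,\Sigma)>-\chi(\Sigma)$. By the Bennequin–Eliashberg inequality [E2], every neighbourhood of $\Sigma$ is overtwisted. The same holds for a parallel copy of $\Sigma$, so some overtwisted disc misses $\Sigma$.

Any two discs that miss $\Sigma$ also miss a third disc close to $\Sigma$. By Lemma 2.1(a), they define one class $c(\Sigma)\in\mathcal O$. Missing a given disc is an open condition, so $c(\Sigma)$ is invariant under isotopies that keep the boundary transverse. Two disjoint surfaces of this kind have the same class.

**Lemma 6.1.** *The class $c(\Sigma)$ depends only on $T$ in the following cases: (a) minimal genus Seifert surfaces in $S^3$; (b) spanning discs in the manifold $M$ of Theorem A.*

*Proof.* In both cases, any two such surfaces are joined, up to isotopy, by a sequence in which consecutive surfaces have disjoint interiors. For (a) this is [ST]. For (b) it follows by surgery along innermost discs.

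All these surfaces give the same self-linking number. In case (b) this holds because the Euler class of $M$ is that of the tight structure $\xi$, which vanishes on spheres [E2]. Removing thin boundary collars makes consecutive surfaces disjoint, so their classes agree. ∎

For a Legendrian knot $K$, apply this to the transverse push-off with $sl=tb+|rot|$, using the positive push-off if $rot=0$. When the Bennequin bound is violated, we obtain an isotopy invariant $c(K)\in\mathcal O$. It is equivariant under contactomorphisms.

**Proof of Theorem A(2).** By [D2, §5], $(S^3,\xi_1)$ contains a loose unknot $K$ with the given invariants. Move $K$, a spanning disc and an overtwisted disc in its complement off the ball used for the connected sum. The knots $\varphi^j(K)\subset M$ are loose. They are formally isotopic because $\varphi$ is formally trivial. Their invariants $\varphi^jc(K)$ are distinct by Theorem A(1). ∎

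**Lemma 6.2.** *A contactomorphism of $(S^3,\xi_1)$ that preserves the isotopy class of an oriented non-loose unknot with $tb=1$ is contact isotopic to the identity.*

*Proof.* After a contact isotopy, it is the identity on a standard neighbourhood of the knot. The complement is a tight solid torus with two longitudinal dividing curves. The contact mapping class group of this solid torus rel boundary is trivial [Mi].

We recall the reason. Take a convex meridian disc whose boundary meets the dividing set twice, and discretise an isotopy from this disc to its image [H2]. By tightness, every intermediate disc has a single dividing arc, so every bypass is trivial. We may therefore assume that the meridian disc is fixed. Eliashberg's theorem on the tight ball [E2] finishes the proof. ∎

**Proof of Theorem C.** Loose knots with the given invariants exist [D2, §5], and two of them that miss a common overtwisted disc are isotopic [D2, Theorem 4.1]. Since $\mathcal M$ is transitive on $\mathcal O$, each $o\in\mathcal O$ determines one isotopy class $K_o$ of knots that miss a disc of class $o$. The map $o\mapsto K_o$ is equivariant and onto the set of loose classes.

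(1) The map $o\mapsto c(K_o)$ is equivariant, so the stabiliser of $o$ fixes $c(K_o)$. In $\langle\sigma\rangle*\langle\tau\rangle$, the subgroup $\langle\tau\rangle$ is its own normaliser. So this stabiliser fixes only $o$. Hence $c(K_o)=o$, and $o\mapsto K_o$ is injective.

(2) There is a representative in a Darboux ball. It can be shrunk off any overtwisted disc, so it represents every $K_o$.

For non-loose unknots, transitivity is the coarse classification of Eliashberg and Fraser [EF]. In that classification, the unknot with invariants $(n,\pm(n-1))$ stabilises to a non-loose unknot with $tb=1$. A mapping class that fixes the first also fixes the second, so it is trivial by Lemma 6.2. ∎

## 7. Higher homotopy groups

**Proof of Theorem D.** Here $k\neq1$, so the statement about $\pi_1$ follows from Theorem B and Lemma 2.1 with its proof.

Use §3.3 with $n=p=a+b+2$, an odd prime, and without the summands $V$. Thus $X=B^4$ and $G=\mathbb Z/p$. By (2) and Lemma 3.2, the index on $X$ is $-k$, and $k$ is even.

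Let $\widetilde Q$ be an odd-dimensional sphere of dimension greater than $k$ with a free linear $G$-action, and put $Q=\widetilde Q/G$. An equivariant map $\widetilde Q\to\mathcal C(S^3)$ into the component of $\xi_k$ gives a fibrewise contact boundary for the bundle $\widetilde Q\times_GB^4\to Q$. The relative spin$^c$ structure on $B^4$ is unique, and orientations have trivial monodromy because $p$ is odd.

By (K1), the parametrised moduli space defines a class in $H^k(Q;\mathbb F_p)$. Up to sign, this class is invariant under equivariant homotopy. Let $\theta_i$ be the class of the constant map $\zeta_i$.

Apply the fixed-point localisation formula to the equivariant Euler class of (3), after making $f^G$ transverse to zero. It gives
$$\theta_i=\sum_{x\in(f^G)^{-1}(0)}\operatorname{sign}(x)\,\frac{e(E/E^G)}{e(T_xU/T_xU^G)}.$$
The fractions are computed in $\mathbb F_p[u^{\pm1}]$, where $u$ generates $H^2(BG;\mathbb F_p)$, and then restricted to $Q$.

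The equivariant index is constant on the connected set $\mathcal B_i^G$. So all the fractions equal $\kappa_iu^{k/2}$, where $\kappa_i\ne0$ is a ratio of products of nonzero weights. By Lemma 3.3,
$$\theta_0=0,\qquad\theta_1=\pm\kappa_1u^{k/2}\ne0.$$

The path $h$ is an equivariant homotopy between the two constant maps, with values in $\mathcal D(S^3)$. Suppose that $\mathcal C\to\mathcal D$ were a weak equivalence on the components of $\xi_k$. Since $\widetilde Q\times[0,1]$ is a free $G$-complex, we could push this homotopy into $\mathcal C$ rel its ends, one orbit of cells at a time. This would give $\theta_0=\pm\theta_1$, a contradiction. ∎
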